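\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Rational Curves and Chains of Lines]{Rational Curves on Hypersurfaces and Chains of Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, elementary proof of a theorem of Harris, Roth and Starr:
on a general hypersurface $X\subset\PP^n$ of degree $d<\frac{n+1}{2}$, the
smooth rational curves of any given degree form an integral, local complete
intersection scheme of the expected dimension. The proof also shows that this
scheme is normal, and it applies to every smooth hypersurface of degree
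$d\leq\frac{n+1}{3}$.

There are three ingredients:
\begin{enumerate}
\item A parameter count for non-free lines.
\item An induction on the length of a chain of lines.
\item A rescaling of variables which turns the equations of a rational curve
into the equations of a chain of lines.
\end{enumerate}
\end{abstract}

\maketitle

\section{Summary}

\subsection{Brief Summary}

We work over $\CC$. Given a hypersurface $X\subset\PP^n$, write $R_e(X)$ for
the open part of $\operatorname{Hilb}^{et+1}(X)$ whose points are the smooth
rational curves of degree $e$. Our aim is a simple proof of the main theorem
of \cite{HRS}.

\begin{thm}\label{thm-main}
Suppose $n>2$ and $1\leq d<\frac{n+1}{2}$, and let $X\subset\PP^n$ be a
general hypersurface of degree $d$. Then for all $e\geq1$ the scheme $R_e(X)$
is an integral, normal, local complete intersection of dimension
$(n+1-d)e+(n-4)$, except that it is empty when $n=3$ and $e\geq3$.
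\end{thm}

The exception is not mentioned in \cite{HRS}, but it is forced: if $n=3$ then
$X$ is a plane, and smooth plane curves of degree at least $3$ have positive
genus. Normality is a by-product of the proof.

The proof rests on one observation. Let $F$ be the equation of $X$. A
parametrized rational curve on $X$ is given by vectors $x_0,\dots,x_e$ with
\[
F(x_0+x_1t+\dots+x_et^e)=0 \quad\text{identically in } t,
\]
which amounts to $de+1$ equations. Replace each $x_i$ by $s^{i^2}x_i$ and keep
only the lowest power of $s$ in each equation. What remains is precisely the
system of $de+1$ equations
\[
F(x_i+tx_{i+1})=0 \quad\text{identically in } t,\qquad 0\leq i<e,
\]
which describes a chain of lines on $X$. Chains can be studied one line at a
time, and the information we need passes back to rational curves by
semicontinuity.

Generality of $X$ is used only in a count of lines. Replacing that count by
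another gives a second theorem.

\begin{thm}\label{thm-smooth}
If $n>2$ and $1\leq d\leq\frac{n+1}{3}$, the conclusion of
Theorem~\ref{thm-main} holds for every smooth hypersurface $X\subset\PP^n$ of
degree $d$.
\end{thm}

\subsection{Detailed Summary}

In Section~\ref{sec-lines} we count the lines on a general $X$ at which a
certain Jacobian matrix drops rank. In Section~\ref{sec-chains} we deduce that
the equations of chains have independent differentials outside a set of
codimension two. Section~\ref{sec-spec} transfers this to the equations of
rational curves, and Serre's criterion then shows that they define an integral,
normal complete intersection. In Section~\ref{sec-curves} we check that some
solution is an embedding and divide by reparametrization, which proves
Theorem~\ref{thm-main}. Section~\ref{sec-smooth} is needed only for
Theorem~\ref{thm-smooth}. No earlier result about lines or rational curves on
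hypersurfaces is used.

The original proof \cite{HRS} takes place in the Kontsevich space. It combines
a flatness theorem for pointed lines, bend-and-break, the deformation theory of
stable maps, and a combinatorial argument on trees. Beheshti and Kumar
\cite{BK} and Riedl and Yang \cite{RY} developed this method further, reaching
$d\leq n-2$, and \cite{RY} includes a streamlined account of the original
argument. We need none of those four steps. On the other hand, we prove nothing
about the Kontsevich compactification, nor about the larger range of degrees.

For arbitrary smooth hypersurfaces, irreducibility and the expected dimension
were known for cubics \cite{CS}, for $d\leq\frac{e+n}{e+1}$ \cite{BR}, and for
lines when $d\leq n-2$ \cite{Yu}. The circle method gives them for all $e$ when
$n\geq 2^{d-1}(2d-1)$ \cite{BV,BS}. Recent work of Hase-Liu, described in the
introductions of \cite{Bu} and \cite{Mi}, lowers such bounds from exponential
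to quadratic in $d$. As far as we know, Theorem~\ref{thm-smooth} is the first
bound that is linear in $d$ and independent of $e$.

\subsection{Notation}

Put $V=\CC^{n+1}$ and
\[
m=n+1-d.
\]
The hypersurface $X\subset\PP V$ is always smooth, with equation $F$. Thus the
gradient $\nabla F(v)\in V^*$ is nonzero for $v\neq0$. The affine cone
$Y=\{F=0\}\subset V$ is integral of dimension $n$. A \emph{cone} is a closed
subset of a vector space that is stable under scaling. The empty set has
dimension $-\infty$.

\subsection{Acknowledgments}

The idea of reducing to chains of lines comes from \cite{HRS}, where it is
carried out by bend-and-break. The degeneration of a rational normal curve to a
chain of lines by convex weights is a standard toric construction; see
\cite{St}. Gr\"obner and straightening methods were applied to spaces of
polynomial maps by Sottile and Sturmfels \cite{SS} for Grassmannians, by Ruffo
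\cite{Ru} for Lagrangian Grassmannians, and by Movshev \cite{Mo} for quadrics.
Picking out the most balanced term of each coefficient equation also occurs, as
a device for Weyl differencing, in \cite{BY,Mi}. Proposition~\ref{prop-lines}
is an incidence count of the classical kind, as in \cite[V.4]{K}.
Lemma~\ref{lem-smooth} uses the familiar restriction to a diagonal from the
theory of forms in many variables \cite{Bi}, and a bound of the same form for
non-free lines appears in \cite[Corollary 2.5]{BMR}.

\section{Lines on Hypersurfaces}\label{sec-lines}

For $x,y\in V$ write
\[
F(x+ty)=\sum_{j=0}^d\phi_j(x,y)\,t^j ,
\]
so that $\phi_0(x,y)=F(x)$ and $\phi_d(x,y)=F(y)$. Call $(x,y)$ a \emph{link}
if all $\phi_j(x,y)$ vanish, that is, if the span of $x$ and $y$ lies in $Y$.
The two vectors may be linearly dependent or zero. For $x\in Y$, the set $Y_x$
of all $y$ such that $(x,y)$ is a link is the cone defined by the $d$ equations
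$\phi_1(x,\cdot),\dots,\phi_d(x,\cdot)$. In particular $\dim Y_x\geq m$.

Call a link $(x,y)$ \emph{bad} if these $d$ equations have linearly dependent
differentials at $y$, and let $B\subset V^2$ be the closed set of bad links.
The differential of $F(x+ty)$ with respect to $y$ is $t\,\nabla F(x+ty)$.
Hence a link is bad if and only if
\begin{equation}\label{eq-bad}
\lambda\bigl(\nabla F(x+ty)\bigr)=0
\end{equation}
for some nonzero linear functional $\lambda$ on the polynomials in $t$ of
degree less than $d$. Here $\lambda$ is applied to each coordinate. (For
independent $x,y$ this says that the line they span is not free, but we do not
need this interpretation.)

Everything we use about $X$ is contained in the following property, which does
not involve $e$.

\begin{defn}
We say that $\cL(X)$ holds if $X$ is smooth, $2d\leq n$, and $\dim B<2m$.
\end{defn}

\begin{prop}\label{prop-lines}
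For general $F$ we have $\dim B\leq n+1$. Consequently $\cL(X)$ holds for a
general $X$ of degree $d<\frac{n+1}{2}$.
\end{prop}

\begin{proof}
The linearly dependent links are the pairs $(av,bv)$ with $v\in Y$ and
$a,b\in\CC$. They form a set of dimension $n+1$.

The triples $(x,y,[\lambda])$ with $x,y$ independent and
$[\lambda]\in\PP^{d-1}$ form a variety of dimension $2n+d+1$. Fix one, and
choose coordinates $z_0,\dots,z_n$ in which $x,y$ are the first two basis
vectors. Write
\[
F\equiv G(z_0,z_1)+\sum_{i=2}^n z_iG_i(z_0,z_1) \pmod{(z_2,\dots,z_n)^2}.
\]
Then $(x,y)$ is a link satisfying \eqref{eq-bad} if and only if $G=0$ and
$\lambda(G_i(1,t))=0$ for $2\leq i\leq n$. These are $(d+1)+(n-1)=n+d$
independent linear conditions on $F$. So for general $F$, the triples
satisfying them form a set of dimension at most $(2n+d+1)-(n+d)=n+1$.

Finally, $n+1<2m$ is equivalent to $d<\frac{n+1}{2}$.
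\end{proof}

\section{Chains of Lines}\label{sec-chains}

Let $h=(h_1,\dots,h_r)$ be homogeneous polynomials of positive degree on
$\AAA^M$. Denote their zero scheme by $Z(h)$, and let $\Sigma(h)\subset Z(h)$
be the cone of points at which their differentials are linearly dependent.

\begin{defn}
We say that $\cN(h)$ holds if $\dim\Sigma(h)\leq M-r-2$.
\end{defn}

\begin{lem}\label{lem-serre}
If $\cN(h)$ holds, then $Z(h)$ is an integral, normal complete intersection of
dimension $M-r$.
\end{lem}

\begin{proof}
Every component of $Z(h)$ has dimension at least $M-r$, so none lies in
$\Sigma(h)$. Outside $\Sigma(h)$ the scheme is smooth of dimension $M-r$. It is
therefore a complete intersection, hence Cohen--Macaulay, and it is regular in
codimension one. By Serre's criterion \cite[Theorem 23.8]{Ma} it is normal, so
its components are disjoint. They all contain the origin, so there is only one.
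\end{proof}

A \emph{chain} of length $e\geq0$ is a tuple $(x_0,\dots,x_e)\in Y^{e+1}$ in
which each consecutive pair is a link. Chains form the subscheme
$C_e=Z(g)\subset V^{e+1}$, where $g=(g_0,\dots,g_{de})$ is given by
$g_0=F(x_0)$ and
\[
g_{di+j}=\phi_j(x_i,x_{i+1}),\qquad 0\leq i<e,\quad 0\leq j\leq d.
\]
The definition is consistent, because both prescriptions for $g_{di}$ give
$F(x_i)$. In this case $M-r=(n+1)(e+1)-(de+1)=n+me$. Write
$\Sigma_e=\Sigma(g)$.

\begin{prop}\label{prop-chains}
Suppose that $\cL(X)$ holds. Then $\dim\Sigma_e\leq n+me-2$ for all $e\geq0$.
In other words $\cN(g)$ holds, and so $C_e$ is integral of dimension $n+me$.
\end{prop}

\begin{proof}
If $d=1$ the $g_k$ are independent linear forms and $\Sigma_e$ is empty. So
assume $d\geq2$. We use induction on $e$, starting from $\Sigma_0=\{0\}$. Let
$e\geq1$, and divide $\Sigma_e$ according to the last link $(x_{e-1},x_e)$.

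\emph{The last link is not bad.} The variable $x_e$ occurs only in the last
$d$ equations, and their differentials with respect to $x_e$ are independent.
So a linear relation among the differentials of the $g_k$ involves only the
earlier equations, which means that $(x_0,\dots,x_{e-1})\in\Sigma_{e-1}$. Given
this point, $x_e$ lies in the open part of $Y_{x_{e-1}}$ where the $d$
differentials are independent, and that part has dimension at most $m$. These
chains therefore form a set of dimension at most
$\dim\Sigma_{e-1}+m\leq n+me-2$.

\emph{The last link is bad.} If $e=1$, these chains form the set $B$, and
$\dim B\leq 2m-1\leq n+m-2$ because $d\geq2$. Suppose $e\geq2$. The chains in
question lie in $C_{e-2}\times B$, and by induction $C_{e-2}$ is irreducible of
dimension $n+m(e-2)$. We must bound their dimension by
$\dim C_{e-2}+2m-2$.

Those with $x_{e-1}=0$ lie in $C_{e-2}\times\{0\}\times Y$. This suffices,
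since $2d\leq n$ gives $\dim Y=n\leq 2m-2$.

Now fix a bad link $(x_{e-1},x_e)$ with $x_{e-1}\neq0$. As $(x_{e-2},x_{e-1})$
is a link, $x_{e-2}$ lies in the hyperplane $\ker\nabla F(x_{e-1})$. This is a
nontrivial condition on $C_{e-2}$, because $C_{e-2}$ contains the constant
chains $(v,\dots,v)$ for all $v\in Y$, and $Y$ lies in no hyperplane. Hence the
chains with $x_{e-1}\neq0$ form a set of dimension at most
\[
(\dim C_{e-2}-1)+\dim B\leq\dim C_{e-2}+2m-2. \qedhere
\]
\end{proof}

\section{Specializations}\label{sec-spec}

Fix $e\geq1$. For $x=(x_0,\dots,x_e)\in V^{e+1}$ write
\[
F(x_0+x_1t+\dots+x_et^e)=\sum_{k=0}^{de}f_k(x)\,t^k .
\]
Put $f=(f_0,\dots,f_{de})$ and $Q_e=Z(f)\subset V^{e+1}$. For $s\in\CC$ define
\[
s*x=(x_0,\ sx_1,\ s^4x_2,\ \dots,\ s^{e^2}x_e).
\]

\begin{lem}\label{lem-spec}
There are integers $w_k$ such that $f^s_k(x):=s^{-w_k}f_k(s*x)$ is a polynomial
in $s$ and $x$, and $f_k^0=g_k$.
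\end{lem}

\begin{proof}
Let $\Phi$ be the symmetric $d$-linear form with $\Phi(v,\dots,v)=F(v)$. Then
\[
f_k(s*x)=\sum_{i_1+\dots+i_d=k}
s^{\,i_1^2+\dots+i_d^2}\;\Phi(x_{i_1},\dots,x_{i_d}),
\]
with indices between $0$ and $e$. Let $w_k$ be the least exponent of $s$ in
this sum. If two indices differ by at least $2$, moving each one step toward
the other preserves their sum and lowers the exponent. Write $k=di+j$ with
$0\leq i<e$ and $0\leq j\leq d$. It follows that the least exponent occurs
exactly when $d-j$ of the indices equal $i$ and the other $j$ equal $i+1$. The
corresponding terms add up to the coefficient of $t^j$ in $F(x_i+tx_{i+1})$,
which is $g_k$.
\end{proof}

\begin{thm}\label{thm-Q}
Suppose that $\cL(X)$ holds. Then $Q_e$ is an integral, normal complete
intersection of dimension $n+me$.
\end{thm}

\begin{proof}
The sets $\Sigma(f^s)$, for $s\in\AAA^1$, are the fibers of a closed subset of
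$V^{e+1}\times\AAA^1$. They are cones, and a nonempty cone attains its
dimension at the origin. So $\dim\Sigma(f^s)$ is upper semicontinuous in $s$.
For $s=0$ the set is $\Sigma_e$, by Lemma~\ref{lem-spec}. For $s\neq0$ the
linear automorphism $x\mapsto s*x$ carries it onto $\Sigma(f)$. Therefore
\[
\dim\Sigma(f)\leq\dim\Sigma_e\leq n+me-2
\]
by Proposition~\ref{prop-chains}. Thus $\cN(f)$ holds, and
Lemma~\ref{lem-serre} applies.
\end{proof}

\section{Smooth Rational Curves}\label{sec-curves}

Let $U_e\subset Q_e$ be the open subscheme of those $x$ for which
\[
[a:b]\longmapsto\Bigl[\sum_i a^{e-i}b^i x_i\Bigr]
\]
is defined everywhere and is a closed embedding $\PP^1\to X$. We must show that
$U_e$ is not empty. We use the standard fact that a morphism of proper schemes
over a noetherian base which is a closed embedding on one fiber is a closed
embedding over a neighborhood of that fiber \cite[Proposition 4.6.7]{EGA}.

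\begin{lem}\label{lem-nonempty}
Suppose that $\cL(X)$ holds and $n\geq4$. Then $U_e$ is nonempty.
\end{lem}

\begin{proof}
There is a chain $(v_0,v_1,v_2,v_3)$ of linearly independent vectors. If
$m\geq4$, choose them one after another, using $\dim Y_v\geq m$. Otherwise
$(n,d)=(4,2)$, so $F=z_0z_2+z_1z_3+z_4^2$ in suitable coordinates, and the
first four basis vectors will do. By repeating terms of this chain, we obtain a
chain of length $e$ whose entries in any prescribed set of at most four
positions are independent. Since $C_e$ is irreducible, there is a single chain
$\bar x\in C_e$ in which every set of at most four entries is independent.

Define $\Gamma\subset\PP^e\times\AAA^1$ by the equations
\[
u_iu_j=s^{2(j-i-1)}u_{i+1}u_{j-1},\qquad j\geq i+2 .
\]
For $s\neq0$ the fiber $\Gamma_s$ is the rational normal curve
$u_i=s^{i^2}a^{e-i}b^i$. The fiber $\Gamma_0$ is the reduced union of the lines
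joining consecutive coordinate points. Let $\Omega$ be the set of pairs
$(x,s)\in V^{e+1}\times\AAA^1$ such that $u\mapsto\sum u_ix_i$ defines a closed
embedding $\Gamma_s\to\PP V$. It is open, since $\Gamma$ is proper over
$\AAA^1$. It contains $(\bar x,0)$, because any two points of $\Gamma_0$, and
any tangent vector to $\Gamma_0$, lie in the span of at most four coordinate
points.

Every component of the locus $\{f^s(x)=0\}\subset V^{e+1}\times\AAA^1$ has
dimension at least $n+me+1>\dim C_e$. So no component lies in the fiber $s=0$.
A component through $(\bar x,0)$ therefore contains a point $(x,s)\in\Omega$
with $s\neq0$, and then $s*x\in U_e$.
\end{proof}

\begin{prop}\label{prop-final}
Suppose that $\cL(X)$ holds and $n>2$. Then the conclusion of
Theorem~\ref{thm-main} holds for $X$.
\end{prop}

\begin{proof}
If $n=3$ then $X$ is a plane, so $R_e(X)$ is empty for $e\geq3$ and $U_e$ is
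nonempty for $e=1,2$. If $n\geq4$ then $U_e$ is nonempty by
Lemma~\ref{lem-nonempty}. In all the nonempty cases, Theorem~\ref{thm-Q} shows
that $U_e$ is an integral, normal, local complete intersection of dimension
$n+me$.

The quotient $U_e/\mathbb{G}_m\subset\PP(V^{e+1})$ is the open subscheme of
$\operatorname{Hom}(\PP^1,X)$ representing closed embeddings of degree $e$. A
family of such embeddings over a scheme $T$ is the same thing as a $T$-point of
$R_e(X)$ together with an isomorphism from $\PP^1_T$ to the corresponding
family of curves. Families of smooth rational curves are \'etale locally
trivial, so $U_e/\mathbb{G}_m\to R_e(X)$ is a $\mathrm{PGL}_2$-torsor. Hence
$U_e\to R_e(X)$ is smooth and surjective of relative dimension $4$. The
properties of being integral, normal, and a local complete intersection all
descend along such a morphism. Finally
\[
\dim R_e(X)=n+me-4=(n+1-d)e+(n-4). \qedhere
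\]
\end{proof}

Propositions~\ref{prop-lines} and~\ref{prop-final} together prove
Theorem~\ref{thm-main}.

\section{Arbitrary Smooth Hypersurfaces}\label{sec-smooth}

To prove Theorem~\ref{thm-smooth} we need only a substitute for
Proposition~\ref{prop-lines}.

\begin{lem}\label{lem-smooth}
For every smooth $X$ we have $\dim B\leq n+d$.
\end{lem}

\begin{proof}
Fix $\lambda\neq0$, and let $B_\lambda\subset V^2$ be the cone defined by
\eqref{eq-bad}. The polynomials $(1+ct)^{d-1}$, for $c\in\CC$, span the
polynomials of degree less than $d$. So we can choose $c$ with
$\lambda((1+ct)^{d-1})\neq0$. For $v\neq0$ we then have
\[
\lambda\bigl(\nabla F(v+t\,cv)\bigr)
=\lambda\bigl((1+ct)^{d-1}\bigr)\,\nabla F(v)\neq0 .
\]
Thus $B_\lambda$ meets the $(n+1)$-dimensional subspace
$\{(v,cv):v\in V\}$ at most in the origin, which forces
$\dim B_\lambda\leq n+1$. Since $B$ is covered by the sets $B_\lambda$ with
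$[\lambda]\in\PP^{d-1}$, we get $\dim B\leq n+d$.
\end{proof}

If $3d\leq n+1$, then $2d\leq n$ and $n+d<2m$. So $\cL(X)$ holds for every
smooth $X$ of degree $d$, and Theorem~\ref{thm-smooth} follows from
Proposition~\ref{prop-final}.

\end{document}
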